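\documentclass[reqno]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\e{\mathrm e}
\newcommand\di{\mathrm d}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cS{\mathcal S}
\newcommand\cN{\mathcal N}
\newcommand\cF{\mathcal F}
\newcommand\cT{\mathcal T}
\newcommand\bB{\mathbf B}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\pa}[1]{\left( #1 \right)}

\begin{document}

\title[Gapped chiral PEPS]
{Hall conductance and the existence of gapped chiral projected entangled pair states}
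\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every translation invariant Chern insulator on $\Z^2$ has an arbitrarily small perturbation whose ground state is exactly a projected entangled pair state (PEPS) of finite bond dimension. The perturbed Hamiltonian has the same spectral gap and the same Hall conductance. Its hopping terms and the correlations of the PEPS decay like $\e^{-r/\log^2 r}$. The tensors are not periodic. We also determine the best possible decay: for concave $w$, there is a free fermion PEPS with nonzero Hall conductance and correlations $O(\e^{-w(r)})$ if and only if $\int^\infty w(r)r^{-2}\,\di r<\infty$. In particular, the no-go theorem of Dubail and Read for exponential decay holds without translation invariance.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Projected entangled pair states (PEPS) describe a quantum lattice system by attaching a tensor to each site and contracting the tensors along the bonds \cite{VC,KSVC}. They are standard variational states in two dimensions, and many gapped phases contain a state that is exactly a PEPS of finite bond dimension. Whether this can happen in a chiral phase, the basic example being a quantum Hall phase, is a well known open question of the subject (see \cite{CGP,CPSV}).

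PEPS with nonzero Hall conductance were found by Wahl, Tu, Schuch and Cirac \cite{WTSC} and by Dubail and Read \cite{DR}. Their examples are translation invariant free fermion states, with correlations that decay as a power of the distance. Dubail and Read proved that a chiral PEPS in this class is never the ground state of a gapped short-range Hamiltonian. Their proof and its extension by Read \cite{R} are algebraic and depend on the Bloch decomposition. Numerical work on interacting chiral PEPS finds long-range tails as well \cite{YWTSC,HVPV}, and it is commonly expected that a chiral PEPS cannot be the gapped ground state of a Hamiltonian with rapidly decaying interactions.

Recent results address neighboring questions. Bachmann, Du and Fraas \cite{BDF} show that frustration-free free fermion models have zero Hall conductance. Bols \cite{Bo} proves that a gapped Fermi projection on $\Z^2$, periodic or not, has an exponentially localized Wannier basis exactly when its Hall conductance vanishes. Unique gapped ground states of nearest neighbor Hamiltonians on an $L\times L$ square can be approximated by PEPS whose bond dimension is polynomial in $L$ \cite{O}. None of this decides whether a chiral phase contains an exact PEPS of bounded bond dimension. To our knowledge, no chiral PEPS was known whose correlations decay faster than every power.

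In this article we construct such states in every integer quantum Hall phase, arbitrarily close to any given periodic Chern insulator. They are ground states of gapped Hamiltonians whose terms decay like $\e^{-r/\log^2r}$. This is the decay of the quasi-adiabatic evolution by which gapped phases are compared \cite{BMNS}. We also prove a matching obstruction. Decay $\e^{-w(r)}$ can be achieved when $\int^\infty w(r)r^{-2}\di r$ converges. When it diverges, a nonzero Hall conductance forces the logarithm of the Schmidt rank of a disc to grow faster than the perimeter. The integral is familiar from Ingham's theorem on Fourier transforms of compactly supported functions \cite{I}.

Both results rest on the description of the Hall conductance used by Germinet, Klein and Schenker \cite{GKS} for ergodic Landau Hamiltonians, which goes back to \cite{BES,ASS,AG}. A decay condition on the projection $P$ makes $\tr(P-\Gamma P\Gamma^*)^3$ an integer that depends continuously on $P$, where $\Gamma$ inserts a unit of flux. In \cite{GKS} this integer forces delocalization at some energy. Here it forces eigenvalues into the entanglement spectrum on every scale. To see them we apply the index to nonorthogonal projections, obtained from $P$ by an imaginary gauge transformation, and combine it with a trace identity of Elbau and Graf \cite{EG} and a convexity argument. In the construction, the same integer carries the Hall conductance to a limit of operators with growing periods, for which there is no Bloch bundle.

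The construction has other antecedents. Barthel, Kliesch and Eisert \cite{BKE} observed that a two-dimensional multiscale tensor network of bounded bond dimension can be flattened into a PEPS. Swingle and McGreevy \cite{SM} described Chern insulators by multiscale networks with quasi-local layers, and Li and Mong \cite{LM} discussed the obstruction to strictly local layers of bounded size. For the relation of such networks to wavelets see \cite{HSWCES}. We split the lowest Landau level into scales by operators with Gaussian decay, and truncate them with an accuracy that improves rapidly with the scale. The coarse scales are sparse enough for the additional wires to fit into the plane.

Our tensors depend on the site, and our Hamiltonians do not have finite range. For free fermion states both features are necessary, the first by \cite{DR} and the second by Corollary~\ref{corexp}. We do not decide whether an interacting chiral PEPS can be gapped and translation invariant, or can have exponentially decaying correlations.

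\section{Definitions and main results}

We consider fermions with one-particle space $\cH=\ell^2(\Z^2;\C^n)$. The kernel of an operator $S$ on $\cH$ is denoted by $S(x,y)$. A \emph{weight} is a continuous, increasing, concave function $w$ on $[0,\infty)$ with $w(0)=0$ and $w(r)/\log r\to\infty$ as $r\to\infty$. Weights are subadditive, so the operators with
\begin{equation}
\norm{S}_w:=\sum_{v\in\Z^2}\e^{w(\abs v)}\sup_{x\in\Z^2}\norm{S(x+v,x)}<\infty
\end{equation}
form a Banach $*$-algebra. Our results depend on whether
\begin{equation}\label{ingham}
\int_1^\infty\frac{w(r)}{r^2}\,\di r<\infty .
\end{equation}
This holds if $w(r)=r/\log^2r$ for large $r$, and fails for $r/\log r$ and for linear $w$. A bound $\norm{S(x,y)}\le C\e^{-w(\abs{x-y})}$ implies $\norm S_{w/2}<\infty$, so pointwise bounds would lead to the same statements.

We identify $\R^2$ with $\C$, put $x_*=(\frac12,\frac12)$, and let $\Gamma$ be multiplication by $\gamma(x)=(x-x_*)/\abs{x-x_*}$. The Hall conductance of an orthogonal projection $P$ with $\norm P_w<\infty$ is the integer
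\begin{equation}\label{hall}
\sigma_H(P):=\tr\pa{P-\Gamma P\Gamma^*}^3 .
\end{equation}
For ergodic families it agrees with the Kubo formula, and for periodic $P$ it is the Chern number of the Bloch bundle, suitably oriented \cite{BES,ASS,AG}.

Let $a^*(f),a(f)$, $f\in\cH$, be the creation and annihilation operators. The \emph{free fermion state} $\varrho_P$ is the unique state with
\begin{equation}\label{fock}
\varrho_P\pa{a(f)a^*(f)}=0\ \text{ for } f\in\Ran P,\qquad
\varrho_P\pa{a^*(f)a(f)}=0\ \text{ for } f\in\Ker P .
\end{equation}
Its two-point function is the kernel of $P$, and Wick's rule gives all other correlations. If $H$ is a bounded self-adjoint operator with a spectral gap at $0$ and $P=\chi_{(-\infty,0)}(H)$, then $\varrho_P$ is the unique ground state of the second quantization of $H$, and it is gapped.

We write fermionic PEPS in terms of Grassmann variables. Suppose that each nearest neighbor bond carries at most $m$ oriented \emph{wires}; the \emph{bond dimension} is then at most $2^m$. A wire $e$ has two variables: $\bar\theta_e$ belongs to its initial site and $\theta_e$ to its final site. Each site also has $n$ physical variables, and the Fock space of a finite set $\Lambda\subset\Z^2$ is the space of polynomials in the physical variables of $\Lambda$. A \emph{tensor} at $x$ is a polynomial $\mathsf T_x$ of definite parity in the variables belonging to $x$. It is \emph{Gaussian} if it is a product of linear forms times the exponential of a quadratic form. Given a tensor at each site, we set
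\begin{equation}\label{contract}
\mathsf T_\Lambda:=\int\prod_{e\subset\Lambda}\di\bar\theta_e\,\di\theta_e\,\e^{-\bar\theta_e\theta_e}\ \prod_{x\in\Lambda}\mathsf T_x .
\end{equation}
This is a polynomial in the variables of the wires crossing the boundary of $\Lambda$, with coefficients in the Fock space. Let $\cS_\Lambda$ be the span of these coefficients. Thus $\cS_\Lambda$ consists of the vectors obtained from all possible boundary conditions.

A state is a \emph{PEPS} if, for some finite $m$ and some fixed family of tensors, it is the weak-$*$ limit of the states given by unit vectors $\Psi_j\in\cS_{\Lambda_j}$, where $\Lambda_j\uparrow\Z^2$. The PEPS is \emph{independent of boundary conditions} if $\cS_\Lambda\ne\{0\}$ for all $\Lambda$ and every such sequence converges to it.

For $\Lambda\subset\Lambda'$, the reduced density matrix in $\Lambda$ of a vector in $\cS_{\Lambda'}$ is supported on $\cS_\Lambda$. Hence the reduced density matrices of a PEPS $\varrho$ satisfy
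\begin{equation}\label{arealaw}
\log_2\rank\pa{\varrho|_\Lambda}\le\log_2\dim\cS_\Lambda\le m\abs{\partial\Lambda},
\end{equation}
where $\partial\Lambda$ is the set of bonds leaving $\Lambda$.

Our first theorem produces gapped chiral PEPS.

\begin{theorem}\label{thmexist}
Let $H_0$ be a translation invariant self-adjoint operator on $\cH$ with an exponentially decaying kernel and a spectral gap at $0$, and let $P_0=\chi_{(-\infty,0)}(H_0)$. Let $w$ be a weight satisfying \eqref{ingham}, and let $\varepsilon>0$. Then there is a unitary operator $U$ with $\norm{U-1}_w<\varepsilon$ such that $P=UP_0U^*$ has the following properties.
\begin{enumerate}
\item[(i)] $\varrho_P$ is a PEPS with Gaussian tensors, independent of boundary conditions.
\item[(ii)] $\sigma_H(P)=\sigma_H(P_0)$.
\end{enumerate}
This PEPS is the ground state for $H=UH_0U^*$, which has the same spectrum as $H_0$ and satisfies $\norm{H-H_0}_w\le\varepsilon(2+\varepsilon)\norm{H_0}_w$.
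\end{theorem}

For example, $H_0$ may be the Haldane model, or the Hofstadter model at rational flux with a magnetic unit cell taken as one site.

The second theorem assumes neither periodicity nor ergodicity. We write $\Lambda_L=\{x\in\Z^2;\ \abs{x-x_*}\le L\}$.

\begin{theorem}\label{thmrank}
Let $w$ be a weight, and let $P$ be an orthogonal projection with $\norm P_w<\infty$ and $\sigma_H(P)\ne0$. Then there are constants $c,C>0$ such that
\begin{equation}\label{rankbound}
\log_2\rank\pa{\varrho_P|_{\Lambda_L}}\ge cL\int_1^{\sqrt L}\frac{w(r)}{r^2}\,\di r-CL\qquad\text{for all } L\ge1 .
\end{equation}
\end{theorem}

Together with \eqref{arealaw}, the two theorems give the exact threshold.

\begin{corollary}
Let $w$ be a weight. There exists an orthogonal projection $P$ (for some $n$) with $\norm P_w<\infty$ and $\sigma_H(P)\neq0$, such that $\varrho_P$ is a PEPS, if and only if $w$ satisfies \eqref{ingham}.
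\end{corollary}

By the Combes--Thomas estimate, the Fermi projection of a gapped Hamiltonian with an exponentially decaying kernel decays exponentially. Taking $w$ linear we obtain the following extension of \cite{DR} to arbitrary disorder and arbitrary tensors.

\begin{corollary}\label{corexp}
Let $H$ be a self-adjoint operator on $\cH$ with $\norm{H(x,y)}\le C\e^{-c\abs{x-y}}$ and a spectral gap at $0$. If its Fermi projection $P$ has nonzero Hall conductance, then $\rank(\varrho_P|_{\Lambda_L})\ge\e^{c'L\log L}$ for some $c'>0$ and all large $L$. In particular, $\varrho_P$ is not a PEPS, even with non-Gaussian tensors that depend on the site.
\end{corollary}

Section~\ref{sectech} contains the facts we need about the index and about Gaussian tensors. Theorem~\ref{thmexist} is proved in Section~\ref{secexist} and Theorem~\ref{thmrank} in Section~\ref{secrank}; these two sections are independent of each other. The splitting of the lowest Landau level is derived in Appendix~\ref{applandau}. The letters $c,C$ stand for positive constants whose values may change from line to line.

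\section{Technicalities}\label{sectech}

\subsection{The index for idempotents}
Let $\norm{\cdot}_p$ denote the Schatten norms, let $\chi$ be the characteristic function of $\Lambda_L$, $L\ge1$, and let $\bar\chi=1-\chi$. We use the Banach algebra norm
\begin{equation}
\norm S_*:=\sum_{v\in\Z^2}(1+\abs v)^2\sup_x\norm{S(x+v,x)}\le C\norm S_w .
\end{equation}
At most $CL\abs v$ pairs $(x,x+v)$ have exactly one point in $\Lambda_L$. Decomposing $S$ into its diagonals, we get
\begin{equation}\label{cut}
\norm{\chi S\bar\chi}_1\le CL\norm S_*,\qquad \norm{\chi S\bar\chi}_2\le C\sqrt L\norm S_* .
\end{equation}
We also have
\begin{equation}\label{gamma}
\abs{\gamma(x)-\gamma(y)}\le\frac{2\abs{x-y}}{\max\{\abs{x-x_*},\abs{y-x_*}\}} .
\end{equation}
As in \cite{AG} and \cite[Section~4]{GKS}, the decomposition into diagonals then shows that $D=S-\Gamma S\Gamma^*$ satisfies
\begin{equation}\label{three}
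\norm D_3\le C\norm S_*,\qquad \norm{D-\chi D\chi}_3\le CL^{-1/3}\norm S_* .
\end{equation}
So \eqref{hall} defines $\sigma_H(E)$ for every idempotent $E$ with $\norm E_*<\infty$, self-adjoint or not.

\begin{lemma}\label{lemindex}
On the set of idempotents with $\norm E_*<\infty$, the function $\sigma_H$ is integer valued and locally constant.
\end{lemma}

\begin{proof}
Continuity follows from \eqref{three}. For integrality we use the algebraic argument behind the index of \cite{ASS}. With $E'=\Gamma E\Gamma^*$, $D=E-E'$ and $B=1-E-E'$, we have $BD=-DB$ and $B^2=1-D^2$. For $\lambda\ne0,\pm1$, the operator $B$ therefore maps the generalized eigenspace of $D$ for $\lambda$ bijectively onto the one for $-\lambda$. By Lidskii's theorem, $\tr D^3$ is the difference of the algebraic multiplicities of $1$ and $-1$.
\end{proof}

\subsection{A trace identity}
Let $Q,Q'$ be similar finite matrices and $D=Q-Q'$. Then (cf.\ \cite{EG})
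\begin{equation}\label{cubic}
\tr D^3=-3\tr\pa{(Q-Q^2)D}-3\tr\pa{(Q'-Q'^2)D}.
\end{equation}
Indeed, by cyclicity the left side minus the right side equals $\tr(3Q^2-2Q^3)-\tr(3Q'^2-2Q'^3)=0$.

\subsection{Linear networks and Gaussian tensors}
A \emph{linear network} consists of oriented wires, at most $m$ on each bond, finitely many \emph{sources} at each site, and a matrix $M_x$ for each site $x$. The columns of $M_x$ are indexed by the sources at $x$ and the wires entering $x$. Its rows are indexed by the $n$ physical modes at $x$ and the wires leaving $x$.

A \emph{path} is a sequence of such indices in which consecutive terms are the column and the row of a nonzero entry of some $M_x$. Its amplitude is the product of these entries. We require that no path visit a wire twice, and that only finitely many paths start at any given source. The \emph{orbital} $f_u\in\cH$ of a source $u$ is the finitely supported vector whose component at a physical mode is the sum of the amplitudes of the paths from $u$ to that mode.

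For finite $\Lambda$, summing over paths that use only the matrices $M_x$, $x\in\Lambda$, gives a matrix $M_\Lambda$. It maps the sources in $\Lambda$ and the wires entering $\Lambda$ to the physical modes in $\Lambda$ and the wires leaving $\Lambda$. Let $\cN_\Lambda\subset\ell^2(\Lambda;\C^n)$ be the orthogonal complement of the physical parts of the vectors in $\Ran M_\Lambda$. Cutting each path at its last entrance into $\Lambda$, we see that $\cN_\Lambda$ increases with $\Lambda$ and is orthogonal to every orbital. Moreover,
\begin{equation}\label{dimN}
\dim\cN_\Lambda\ge n\abs\Lambda-\#\{\text{sources in }\Lambda\}-m\abs{\partial\Lambda}.
\end{equation}

\begin{lemma}\label{lemnetwork}
Suppose that the orbitals of a linear network are linearly independent, and let $P$ be the orthogonal projection onto their closed span. If $\bigcup_\Lambda\cN_\Lambda$ is dense in $\Ker P$, then $\varrho_P$ is a PEPS with Gaussian tensors, independent of boundary conditions.
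\end{lemma}

\begin{proof}
Let $\bar\zeta$ list the physical variables at $x$ and the variables $\bar\theta_e$ of the wires leaving $x$, and let $\theta$ list the variables of the wires entering $x$. We set
\begin{equation}\label{tensor}
\mathsf T_x=\Big(\prod_{u\text{ source at }x}\bar\zeta\cdot M_x\delta_u\Big)\exp\pa{\bar\zeta\cdot M_x\theta}.
\end{equation}
Write each linear factor as $\pm\int\di\eta_u\exp\pa{(\bar\zeta\cdot M_x\delta_u)\eta_u}$ with a new Grassmann variable $\eta_u$. Then \eqref{contract} becomes a Gaussian integral. The matrix $M_{\mathrm{int}}$ connecting internal wires to internal wires is nilpotent. Hence $\det(1-M_{\mathrm{int}})=1$, and $(1-M_{\mathrm{int}})^{-1}$ is the sum over paths. It follows that $\mathsf T_\Lambda$ is given, up to a sign, by \eqref{tensor} with $x$ replaced by $\Lambda$.

Cutting each path at its first exit from $\Lambda$, we see that a fixed linear map takes $M_\Lambda\delta_u$ to $f_u$ for all sources $u$ in $\Lambda$. The vectors $M_\Lambda\delta_u$ are thus linearly independent, so $\mathsf T_\Lambda\ne0$ and $\cS_\Lambda\ne\{0\}$.

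If $\Lambda$ contains all paths starting at $u$, then the linear form representing $a^*(f_u)$ is a factor of $\mathsf T_\Lambda$, and hence $a^*(f_u)\cS_\Lambda=\{0\}$. If $f\in\cN_\Lambda$, the derivation representing $a(f)$ annihilates every linear form $\bar\zeta\cdot M_\Lambda y$, and hence $a(f)\cS_\Lambda=\{0\}$. So every weak-$*$ limit point of a sequence of unit vectors $\Psi_j\in\cS_{\Lambda_j}$ satisfies \eqref{fock}, and equals $\varrho_P$.
\end{proof}

\section{Existence of gapped chiral PEPS}\label{secexist}

Let $\Omega=\varprojlim\Z^2/2^j\Z^2$, equipped with Haar measure and the ergodic action of $\Z^2$ by addition. An object whose period is a power of $2$ can be translated by any $\omega\in\Omega$, and so gives a covariant family. For a covariant family of operators we write $\cT(S)=\E\tr S_\omega(0,0)$ for the trace per unit area. It is cyclic, and a covariant orthogonal projection with $\cT(S)=0$ vanishes almost surely. We prove Theorem~\ref{thmexist} in the following more precise form.

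\begin{theorem}\label{thmexist2}
Under the hypotheses of Theorem~\ref{thmexist}, there is a covariant family of unitary operators $U_\omega$, $\omega\in\Omega$, with $\norm{U_\omega-1}_w<\varepsilon$, such that $P_\omega=U_\omega P_0U_\omega^*$ has properties {\rm(i)} and {\rm(ii)} for almost every $\omega$.
\end{theorem}

We may assume $P_0\ne0$. The proof uses three lemmas, which split $\Ran P_0$ into scales, truncate the splitting, and lay it out in the plane. The spaces $\cH_k$ and $\cK_k$ below are $\ell^2$ spaces over periodic subsets of $\Z^2$, with finitely many basis vectors at each point.

\begin{lemma}\label{lemsplit}
There are lengths $\ell_0=1$ and $\ell_k=2^{k-1}\ell_1$, $k\ge1$, with $\ell_1$ a power of $2$, spaces $\cH_k,\cK_k$ with $\cH_0=\cH$, idempotents $p_k$ on $\cH_k$ with $p_0=P_0$, and operators
\[
A_k:\cK_k\to\cH_k,\quad B_k:\cH_{k+1}\to\cH_k,\quad A'_k:\cH_k\to\cK_k,\quad B'_k:\cH_k\to\cH_{k+1},
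\]
each periodic with a period that is a power of $2$, such that for all $k\ge0$
\begin{equation}\label{relations}
\begin{gathered}
A_kA_k'+B_kB_k'=p_k,\qquad A_k'A_k=1,\qquad A_k'B_k=0,\qquad B_k'A_k=0,\\
B_k'B_k=p_{k+1},\qquad B_kp_{k+1}=B_k,\qquad p_{k+1}B_k'=B_k' .
\end{gathered}
\end{equation}
For $k=0$ the kernels of the four operators decay exponentially. For $k\ge1$ the basis vectors of $\cH_k$ and $\cK_k$ are located in $\ell_k\Z^2$, at most $C$ at each point, and the four kernels are bounded by
\begin{equation}\label{gauss}
C\exp\pa{-c\abs{x-y}^2/\ell_k^2},
\end{equation}
with constants independent of $k$. If $d_k$ is the number of basis vectors of $\cK_k$ per unit area, then $\sum_{k\ge0}d_k=\cT(P_0)$.
\end{lemma}

\begin{proof}
Let $\nu$ be the Chern number of $P_0$. It equals $\sigma_H(P_0)$, and so does not depend on the lattice of periods used to compute it. Choose $\ell_1$ so that $N=16\ell_1$ satisfies $N^2>64\abs\nu$. For $k\ge1$ we take $\abs\nu$ copies of the operators of Lemma~\ref{lemlandau}, dilated by $\ell_k$. If necessary we replace them all by their complex conjugates, so that $p_1$ has Chern number $\nu$.

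Over the Brillouin torus of $N\Z^2$, the Bloch bundle of $p_1$ has rank $64\abs\nu$, and that of $P_0$ has rank $64\abs\nu+d$ with $d>0$. Let $\cK_0=\ell^2(N\Z^2;\C^d)$. Complex vector bundles on a two-dimensional torus are classified by rank and Chern number, so there is a continuous isomorphism from the bundle of $1\oplus p_1$ on $\cK_0\oplus\cH_1$ to that of $P_0$. Approximate it uniformly by a trigonometric polynomial, and multiply by $P_0$ on the left and by $1\oplus p_1$ on the right. This gives a real analytic isomorphism $(A_0,B_0)$. Its inverse, composed with $P_0$, is also real analytic, and we call its components $A_0',B_0'$. These operators satisfy \eqref{relations} and have exponentially decaying kernels.

Finally, \eqref{relations} and cyclicity give $\cT(p_k)=d_k+\cT(p_{k+1})$, while $\abs{\cT(p_k)}\le C\ell_k^{-2}\to0$.
\end{proof}

Given numbers $r_k$, let $\tilde A_k,\tilde B_k$ be obtained from $A_k,B_k$ by deleting the matrix elements with $\abs{x-y}>r_k\ell_k$. We set
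\[
\bB_k=B_0\cdots B_{k-1},\qquad \tilde\bB_k=\tilde B_0\cdots\tilde B_{k-1},\qquad \bB_k'=B_{k-1}'\cdots B_0',
\]
empty products being the identity. The relations \eqref{relations} imply $p_kA_k=A_k$ and $p_kB_k=B_k$, and hence
\begin{equation}\label{biorth}
P_0\bB_jA_j=\bB_jA_j,\qquad A_i'\bB_i'\,\bB_jA_j=\delta_{ij},\qquad \bB_k'\,\bB_jA_j=0\ \text{ for } k>j .
\end{equation}

\begin{lemma}\label{lemtrunc}
Let $w$ satisfy \eqref{ingham}, and let $\delta>0$. The $r_k$ can be chosen with
\begin{equation}\label{budget}
\sum_k r_k/\ell_k<\infty
\end{equation}
in such a way that there is an operator $G$ on $\cH$ with $\norm{G-1}_w<\delta$ and
\begin{equation}\label{intertwine}
G\,\bB_jA_j=\tilde\bB_j\tilde A_j\qquad\text{for all } j\ge0 .
\end{equation}
Moreover, $G$ is the limit in $\norm\cdot_w$ of operators $G_k$ whose periods are powers of $2$ and which satisfy \eqref{intertwine} for $j<k$.
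\end{lemma}

\begin{proof}
We set
\[
G_k=1-P_0+\sum_{j<k}\tilde\bB_j\tilde A_jA_j'\bB_j'+\tilde\bB_k\,p_k\,\bB_k' .
\]
By \eqref{biorth}, $G_k$ satisfies \eqref{intertwine} for $j<k$. We have $G_0=1$ and, by \eqref{relations},
\begin{equation}\label{increment}
G_{k+1}-G_k=\tilde\bB_k\big((\tilde A_k-A_k)A_k'+(\tilde B_k-B_k)B_k'\big)\bB_k' .
\end{equation}

The quantity $[S]_\kappa=\sup_x\sum_y\e^{\kappa\abs{x-y}}\norm{S(x,y)}$ is submultiplicative. There is $\kappa_0>0$ such that it is finite for the operators of level $0$ when $\kappa\le\kappa_0$. For the operators of level $k\ge1$, truncated or not, \eqref{gauss} gives the bound $C\exp(C\kappa^2\ell_k^2)$. For $\tilde A_k-A_k$ and $\tilde B_k-B_k$ it gives $C\exp(C\kappa^2\ell_k^2-cr_k^2)$. Since $\sum_{1\le j\le k}\ell_j^2\le2\ell_k^2$, we obtain
\begin{equation}\label{kappabound}
[G_{k+1}-G_k]_\kappa\le\exp\pa{Ck+C\kappa^2\ell_k^2-cr_k^2}\qquad\text{for } k\ge1,\ 0\le\kappa\le\kappa_0 .
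\end{equation}

For $k\ge1$ let $R_k>0$ be the solution of $2w(R_k)=R_k^2/\ell_k^2$. It exists and is unique because $w(r)/r^2$ decreases strictly from $\infty$ to $0$. The $R_k$ increase with $k$, and then the equation gives $R_{k+1}\ge2R_k$. Put $\kappa_k=2w(R_k)/R_k$. Then
\begin{equation}\label{sumkappa}
\sum_{k\ge1}\kappa_k\le4\sum_{k\ge1}\int_{R_k}^{2R_k}\frac{w(r)}{r^2}\,\di r<\infty .
\end{equation}
By concavity, $2w(r)\le2w(R_k)+\kappa_kr=\kappa_k^2\ell_k^2+\kappa_kr$. Also $2w(r)\le C+\kappa_0r$, since \eqref{ingham} implies $w(r)=o(r)$. As $\sum_v\e^{-w(\abs v)}<\infty$, it follows that $\norm S_w\le C\exp(\kappa_k^2\ell_k^2)[S]_\kappa$ with $\kappa=\min\{\kappa_k,\kappa_0\}$. Thus \eqref{kappabound} yields
\[
\norm{G_{k+1}-G_k}_w\le\exp\pa{Ck+C\kappa_k^2\ell_k^2-cr_k^2}\qquad\text{for } k\ge1,
\]
with constants that do not depend on the $r_j$.

We now take $r_0=M$ and $r_k=M(\kappa_k\ell_k+k)$ for $k\ge1$. Then \eqref{budget} follows from \eqref{sumkappa}. As $M\to\infty$ we have $\sum_{k\ge0}\norm{G_{k+1}-G_k}_w\to0$, where the term $k=0$ is controlled by \eqref{increment} and exponential decay. The lemma follows with $G=\lim G_k$ and $M$ large.
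\end{proof}

\begin{lemma}\label{lemwire}
Assume \eqref{budget}. Then there is a linear network, with a bounded number of wires on each bond, whose sources are the basis vectors $u$ of the spaces $\cK_k$, with orbitals $f_u=\tilde\bB_k\tilde A_k\delta_u$. It is the increasing union of subnetworks whose periods are powers of $2$, and the sources of level $k$ have density $d_k$.
\end{lemma}

\begin{proof}
The \emph{nodes} of level $k$ are the basis vectors of $\cK_k$ and of $\cH_k$. Those of $\cH_0$ are the physical modes. Each nonzero matrix element of $\tilde A_k$ or $\tilde B_k$ defines an arrow from one node to another, and $f_u$ is the sum over chains of arrows from $u$ to the physical modes. We have to realize all arrows with boundedly many wires on each bond.

Let $\rho_k$ be the least power of $2$ that is at least $r_{k-1}+r_k+4$, where $r_{-1}=0$. By \eqref{budget} there is $k_1\ge2$ with $\sum_{k\ge k_1}\rho_k/\ell_k<1$. For $k=k_1,k_1+1,\dots$ we choose injections
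\[
\tau_k:\Z/\rho_k\Z\to\{0,\dots,\ell_k-1\}
\]
such that the sets $\Ran\tau_k+\ell_k\Z$ are pairwise disjoint. This is possible because the sets chosen before step $k$ form a union of residue classes modulo $\ell_k$, of density less than $1-\rho_k/\ell_k$.

A node $v$ of level $k\ge k_1$ located at $\ell_k(j_1,j_2)$ is moved to
\[
\pi(v)=\big(\ell_kj_1+\tau_k(j_2),\ \ell_kj_2+\tau_k(j_1)\big).
\]
For a node of lower level, $\pi(v)$ is its original location. We give every node $v$ of level $k$ four chains of wires, each of length $\rho_k\ell_k$: two vertical chains directed toward $\pi(v)$ and two horizontal chains directed away from it. Amplitudes pass unchanged along a chain. At $\pi(v)$, the sum of the amplitudes arriving on the vertical chains is copied onto both horizontal chains. If $v$ is a source, the amplitude of the source is copied instead. If $v$ is a physical mode, the sum is delivered to that mode.

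For an arrow from $u$ to $v$, the choice of $\rho_k$ ensures that the site $(\pi_1(v),\pi_2(u))$ lies both on a horizontal chain of $u$ and on a vertical chain of $v$. There we add the amplitude carried for $u$, multiplied by the matrix element of the arrow, to the amplitude carried for $v$. Operations taking place at the same site are composed into one matrix $M_x$. The arrows form no cycles, and only finitely many nodes can be reached from a source. So we have a linear network with the required orbitals.

The finitely many levels $k<k_1$ put a bounded number of wires on each bond. A horizontal line of $\Z^2$ carries wires of at most one level $k\ge k_1$. The line determines $j_2$ and the class of $j_1$ modulo $\rho_k$, so the points $\pi(v)$ of that level on it are at least $\rho_k\ell_k$ apart. Each of its bonds therefore carries a number of wires bounded independently of $k$. The same applies to vertical lines. The nodes of level at most $k$, with the arrows between them, form the periodic subnetworks.
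\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmexist2}]
We translate the operators $G_k$ and the periodic subnetworks by $\omega\in\Omega$. For any finite number of levels this is a translation by a vector in $\Z^2$, so all identities and bounds above are preserved. In the limit we get covariant families of operators $G_\omega$ and of linear networks, with a common bound $m$ on the number of wires per bond. We suppress $\omega$ from the notation.

For small $\delta$, the orthogonal projection onto $G\Ran P_0$ is
\[
P=GP_0\pa{P_0G^*GP_0+1-P_0}^{-1}P_0G^*,
\]
and $\norm{P-P_0}_w\le C\delta$. The operator
\[
U=\big(PP_0+(1-P)(1-P_0)\big)\pa{1-(P-P_0)^2}^{-1/2}
\]
is unitary and covariant, $P=UP_0U^*$, and $\norm{U-1}_w\le C\delta$. Here the inverse and the square root are given by power series in the Banach algebra. For small $\delta$, property (ii) follows from Lemma~\ref{lemindex}. By cyclicity, $\cT(P)=\cT(P_0)$.

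It remains to check the hypotheses of Lemma~\ref{lemnetwork}. By \eqref{biorth} and \eqref{intertwine}, the periodic operator $(\tilde\bB_j\tilde A_j)_{j<k}$ maps $\bigoplus_{j<k}\cK_j$ into $\Ran P$ and has a bounded left inverse. So the orbitals are linearly independent. By the Bloch decomposition, the orthogonal projection onto the range of this operator has trace per unit area $\sum_{j<k}d_j$. Letting $k\to\infty$, we find that the projection $P'\le P$ onto the closed span of all orbitals satisfies
\[
\cT(P')=\sum_jd_j=\cT(P_0)=\cT(P).
\]
Hence $P'=P$ almost surely.

Let $P''$ be the orthogonal projection onto the closure of $\bigcup_\Lambda\cN_\Lambda$. It is covariant, and $P''\le1-P'$. By \eqref{dimN}, for every square $\Lambda$,
\[
\cT(P'')\ge\frac{\E\dim\cN_\Lambda}{\abs\Lambda}\ge n-\sum_jd_j-m\frac{\abs{\partial\Lambda}}{\abs\Lambda}.
\]
Thus $\cT(P'')\ge\cT(1-P)$, and $P''=1-P$ almost surely. Lemma~\ref{lemnetwork} now gives property (i).
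\end{proof}

\section{Growth of the Schmidt rank}\label{secrank}

Let $P$ and $w$ be as in Theorem~\ref{thmrank}, and put $K=\chi P\bar\chi$. The reduced density matrix of $\varrho_P$ in $\Lambda_L$ is the tensor product of the matrices $\operatorname{diag}(1-\lambda,\lambda)$ over the eigenvalues $\lambda$ of $\chi P\chi$ on $\Ran\chi$. Since $KK^*=\chi P\chi-(\chi P\chi)^2$, we have
\begin{equation}\label{rankK}
\log_2\rank\pa{\varrho_P|_{\Lambda_L}}=\rank K .
\end{equation}
We count the singular values of $K$ by means of the nonnegative convex function
\[
F(s)=\log\det\pa{1+\e^{2s}KK^*}.
\]
Theorem~\ref{thmrank} will be obtained by summing the following estimate over scales.

\begin{theorem}\label{thmscale}
There are constants $h_0\ge1$ and $L_0,c,C>0$, depending only on $P$ and $w$, with the following property. If $h\ge h_0$, $w(r)=12h$, and $L\ge\max\{L_0,2h^2\}$, then
\begin{equation}\label{scale}
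F(2h)-2F(h)\ge cL\,\frac{h^2}r-CL .
\end{equation}
\end{theorem}

The Hall conductance enters through the next lemma. We write $X_1,X_2$ for the position operators.

\begin{lemma}\label{lemedge}
Let $E$ be an idempotent with $\norm E_*\le C_0$ and $\sigma_H(E)\ne0$. Let $r\ge1$ and $s\ge0$, and let $Z=\chi Z\bar\chi$ be an operator with $Z(x,y)=0$ for $\abs{x-y}>r$. Put $Y=(1+ZZ^*)^{-1}$ on $\Ran\chi$. Then, for $L\ge\max\{L_0,2r\}$,
\begin{equation}\label{edge}
L^2\le C\Big(1+\norm{YZ}_2^2+\norm{Z-\e^s\chi E\bar\chi}_2^2\Big)\Big(rL+\sum_{i=1,2}\norm{[Y,X_i]}_2^2\Big),
\end{equation}
where $L_0$ and $C$ depend only on $C_0$ and $n$.
\end{lemma}

\begin{proof}
We set
\[
\epsilon_1=\norm{YZ}_2+\norm{Z-\e^s\chi E\bar\chi}_2,\qquad
\epsilon_2=\frac1L\Big(rL+\sum_i\norm{[Y,X_i]}_2^2\Big)^{1/2},
\]
and write $T=\chi E\chi$, $V=\chi E\bar\chi$, $V'=\bar\chi E\chi$, $T'=\bar\chi E\bar\chi$. From $E^2=E$ we get
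\begin{equation}\label{blocks}
T-T^2=VV',\qquad TV=V(1-T').
\end{equation}
Let $\eta$ be the characteristic function of the ring $\{L-r\le\abs{x-x_*}\le L\}$, which has at most $CrL$ sites. Then $Z=\eta Z$ and $1-Y=ZZ^*Y=\eta(1-Y)\eta$.

We will apply \eqref{cubic} on $\Ran\chi$ with $Q=YT$ and $Q'=\Gamma Q\Gamma^*$. By \eqref{blocks},
\begin{equation}\label{defect}
Q-Q^2=Y(T-T^2)+YT(1-Y)T=(YV)\,V'+(YTZ\,Z^*Y)\,\eta T .
\end{equation}
We have $\norm{YV}_2\le\e^s\norm{YV}_2\le\epsilon_1$. Using \eqref{blocks} again,
\[
\norm{YTZ}_2\le\e^s\norm{YV(1-T')}_2+C\norm{Z-\e^sV}_2\le C\epsilon_1 .
\]
Since $\norm{Z^*Y}\le1$, both factors in parentheses on the right of \eqref{defect} have Hilbert--Schmidt norm at most $C\epsilon_1$.

Next we write $D=Q-Q'=D_0-D_1$, where
\[
D_0=\chi(E-\Gamma E\Gamma^*)\chi,\qquad D_1=(1-Y)D_0+(\Gamma Y\Gamma^*-Y)\,\Gamma T\Gamma^* .
\]
Both operators are bounded in norm by $C$, and $D_1=\eta D_1$. We claim that
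\begin{equation}\label{small}
\norm{D_0\eta}_2+\norm{\eta D_0}_2+\norm{\eta TD_0}_2+\norm{V'D_0}_2\le C\sqrt{r/L}\le C\epsilon_2 .
\end{equation}
For the first two terms this is immediate from \eqref{gamma}. For the other two, let $S$ be $\eta T$ or $V'$. Its nonzero rows have $\abs{x-x_*}\ge L/2$, and for such $x$ we get from \eqref{gamma}
\[
\abs{\gamma(z)-\gamma(y)}\le\abs{\gamma(z)-\gamma(x)}+\abs{\gamma(x)-\gamma(y)}\le\tfrac CL(1+\abs{x-z})(1+\abs{z-y}).
\]
So $SD_0$ is dominated entrywise by $CL^{-1}\hat S\hat E$, where $\hat S(x,z)=(1+\abs{x-z})\norm{S(x,z)}$, and similarly for $\hat E$. We have $\|\hat E\|\le C_0$, and counting entries on each diagonal as for \eqref{cut} gives $\|\hat S\|_2\le C\sqrt{rL}$. This proves \eqref{small}. Only the absolute values of the entries of $D_0$ were used, so \eqref{small} also holds with $\Gamma^*D_0\Gamma$ in place of $D_0$.

The off-diagonal entries of $Y$ are confined to the ring, so \eqref{gamma} gives $\norm{[Y,\Gamma]}_2\le C\epsilon_2$. Together with \eqref{small} this yields $\norm{D_1}_2\le C\epsilon_2$. It now follows from \eqref{cubic}, \eqref{defect} and \eqref{small} that
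\[
\abs{\tr D^3}=3\abs{\tr\pa{(Q-Q^2)(D+\Gamma^*D\Gamma)}}\le C\epsilon_1\epsilon_2 .
\]
Every term in the expansion of $\tr D^3-\tr D_0^3$ contains a factor $D_1=\eta D_1$. The factor cyclically preceding it, multiplied on the right by $\eta$, has Hilbert--Schmidt norm at most $C\epsilon_2$. Hence $\abs{\tr D^3-\tr D_0^3}\le C\epsilon_2^2$. Finally, \eqref{three} gives $\abs{\tr D_0^3-\sigma_H(E)}\le CL^{-1/3}$.

By Lemma~\ref{lemindex}, $\abs{\sigma_H(E)}\ge1$. So for large $L_0$ we have $1\le C\epsilon_2(\epsilon_1+\epsilon_2)$. Considering the cases $\epsilon_2\le1$ and $\epsilon_2>1$ separately, we get $1\le C\epsilon_2(1+\epsilon_1)$, which implies \eqref{edge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmscale}]
By convexity and \eqref{cut},
\begin{equation}\label{trivial}
F(2h)-2F(h)\ge-F(0)\ge-\norm K_2^2\ge-CL .
\end{equation}
This proves \eqref{scale} when $r>h^2$. We may therefore assume $1\le r\le h^2$, so that $L\ge2r$. We set $\kappa=h/r$.

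Let $P^{(r)}$ be obtained from $P$ by deleting the matrix elements with $\abs{x-y}>r$. Then $\|P-P^{(r)}\|_*\le C\e^{-w(r)/2}=C\e^{-6h}$. For $t\in\R^2$ with $\abs t\le\kappa$ we put
\[
P^{(r)}_t=\e^{t\cdot X}P^{(r)}\e^{-t\cdot X}.
\]
By concavity of $w$ we have $\kappa\abs v\le w(\abs v)/12$ for $\abs v\le r$, so $\|P^{(r)}_t\|_*\le C$. The kernel of $(P^{(r)})^2-P^{(r)}$ vanishes for $\abs{x-y}>2r$, so conjugation increases its norm by at most $\e^{2h}$. Hence $N_t=(P^{(r)}_t)^2-P^{(r)}_t$ satisfies $\norm{N_t}_*\le C\e^{-4h}$. For large $h_0$, the formula
\[
E_t=\tfrac12+\big(P^{(r)}_t-\tfrac12\big)(1+4N_t)^{-1/2}
\]
defines a continuous family of idempotents with
\begin{equation}\label{Et}
\|E_t-P^{(r)}_t\|_*\le C\e^{-4h}.
\end{equation}
In particular $E_0$ is close to $P$. By Lemma~\ref{lemindex}, $\sigma_H(E_t)=\sigma_H(P)\ne0$ for all $\abs t\le\kappa$, provided $h_0$ is large.

Now let
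\[
Z=Z(t,s)=\e^s\chi P^{(r)}_t\bar\chi,\qquad \Phi(t,s)=\log\det(1+ZZ^*),
\]
and let $Y$ be as in Lemma~\ref{lemedge}. We regard $Z$ as a finite matrix from the sites of $\Lambda_{L+r}\setminus\Lambda_L$ to those of $\Lambda_L$. Let $\Pi$ be the orthogonal projection onto its graph, that is, onto the range of $W=\binom Z1$. Then $\Phi=\log\det W^*W$ and $\chi\Pi\chi=1-Y$.

Moving $(t,s)$ by $\lambda(t',s')$ conjugates $W$ by $\e^{\lambda g}$, where $g=t'\cdot X+s'\chi$. Up to a term linear in $\lambda$, the function $\Phi$ thus becomes $\log\det(W^*\e^{2\lambda g}W)$. Its second derivative at $\lambda=0$ is
\[
4\tr\pa{\Pi g^2}-4\tr\pa{\Pi g\Pi g}=2\norm{[\Pi,g]}_2^2 .
\]
So $\Phi$ is convex in $(t,s)$, and
\begin{equation}\label{hessian}
\Delta_t\Phi\ge2\sum_i\norm{[Y,X_i]}_2^2,\qquad \partial_s^2\Phi=4\norm{YZ}_2^2 .
\end{equation}

The function $z\mapsto\log(1+z^2)$ is $1$-Lipschitz, and the $\ell^1$ distance between the singular values of two operators is at most the trace norm of their difference. Hence \eqref{cut} gives
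\begin{equation}\label{values}
\abs{\Phi(0,s)-F(s)}\le CL\ \text{ for } 0\le s\le2h,\qquad \Phi(t,0)\le CL\ \text{ for }\abs t\le\kappa .
\end{equation}
We set
\[
\Theta=L+\max\{F(2h)-2F(h),0\},\qquad \varphi(t,s)=\Phi(t,s)-\frac s{2h}F(2h).
\]
By \eqref{values} and convexity, $\varphi\le CL$ on the cone with base $\{\abs t\le\kappa,\ s=0\}$ and vertex $(0,2h)$. Also $\varphi(0,h)\ge-C\Theta$. The cylinder $\{\abs t\le\kappa/4,\ \abs{s-h}\le h/2\}$ lies in this cone and is symmetric about $(0,h)$. Convexity therefore gives $\abs\varphi\le C\Theta$ on the cylinder.

We integrate the Laplacian of $\varphi$, in the variables $(t/\kappa,s/h)$, against a fixed nonnegative test function supported in the cylinder. Two integrations by parts show that at some point $(t,s)$ of the cylinder
\begin{equation}\label{point}
\kappa^2\Delta_t\Phi+h^2\partial_s^2\Phi\le C\Theta .
\end{equation}
Both terms on the left are nonnegative. At this point we apply Lemma~\ref{lemedge} with $E=E_t$. By \eqref{cut},~\eqref{Et}, and the inequalities $s\le3h/2$ and $\Theta\ge L\ge2h^2$, we have
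\[
1+\norm{Z-\e^s\chi E_t\bar\chi}_2^2\le1+C\e^{-5h}L\le C\Theta/h^2 .
\]
Thus \eqref{edge}, \eqref{hessian} and \eqref{point} yield
\[
L^2\le C\,\frac\Theta{h^2}\pa{rL+\frac{r^2\Theta}{h^2}}.
\]
In terms of $y=r\Theta/(h^2L)$ this reads $1\le C(y+y^2)$. So $\Theta\ge cLh^2/r$, and \eqref{scale} follows in view of \eqref{trivial}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmrank}]
We may assume that $L$ is large. Let $h_j=2^jh_0$, define $r_j$ by $w(r_j)=12h_j$, and let $J$ be the largest integer with $2h_J^2\le L$. Dividing \eqref{scale} by $2h_j$, we get
\[
\frac{F(h_{j+1})}{h_{j+1}}-\frac{F(h_j)}{h_j}\ge cL\frac{h_j}{r_j}-\frac{CL}{h_j},\qquad 0\le j\le J .
\]
Since $\norm K\le1$, we have $0\le F(s)\le3s\rank K$ for $s\ge1$. Moreover, $\int_{r_j}^{r_{j+1}}w(r)r^{-2}\di r\le24h_j/r_j$. Summing over $j$ gives
\[
\rank K\ge cL\int_{r_0}^{r_{J+1}}\frac{w(r)}{r^2}\,\di r-CL .
\]
For $r\ge1$ we have $w(r)\le w(1)r$. Hence $r_{J+1}\ge c\sqrt L$, and replacing the limits of integration by $1$ and $\sqrt L$ increases the integral by at most a constant. With \eqref{rankK}, this proves \eqref{rankbound}.
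\end{proof}

\appendix

\section{Splitting of the lowest Landau level}\label{applandau}

Here we construct the operators used in Lemma~\ref{lemsplit}. Sampling and interpolation by the Weierstrass function are classical in Fock spaces \cite{SW,GL}, and the restriction of the lowest Landau level to a lattice appears in \cite{KM}. We call an operator \emph{rapid} if its kernel is bounded by $C\e^{-c\abs{z-z'}^2}$, where each variable ranges over $\C$ or over a subset of $\Z^2$. Rapid operators are bounded, and their products are rapid. Let $\Sigma=2\Z^2\setminus4\Z^2$.

\begin{lemma}\label{lemlandau}
There are rapid, $16\Z^2$-periodic operators $p=p^2$ on $\ell^2(\Z^2)$,
\[
A:\ell^2(\Sigma)\to\ell^2(\Z^2),\qquad B:\ell^2(2\Z^2)\to\ell^2(\Z^2),
\]
and $A',B'$ acting in the opposite directions, which satisfy \eqref{relations} with $p$ and $p'$ in place of $p_k$ and $p_{k+1}$. Here $p'(2x,2y)=p(x,y)$. The Bloch bundle of $p$ for $16\Z^2$ has rank $64$ and Chern number $\pm1$.
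\end{lemma}

\begin{proof}
For $b>0$ let $\cF_b\subset\mathrm L^2(\C)$ consist of the functions $F(z)\e^{-\pi b\abs z^2/2}$ with $F$ entire. This is the lowest Landau level with $b$ states per unit area. Its elements are bounded functions, and the orthogonal projection onto it has the rapid kernel
\[
\Pi_b(z,z')=b\exp\pa{\pi b\,z\bar z'-\tfrac{\pi b}2\abs z^2-\tfrac{\pi b}2\abs{z'}^2}.
\]
It commutes with the magnetic translations $(U^b_vf)(z)=\e^{i\pi b\operatorname{Im}(\bar vz)}f(z-v)$.

Let $\sigma$ be the Weierstrass sigma function of $\Z+i\Z$, and let $\vartheta(z)=\sigma(z)\e^{-\pi\abs z^2/2}$. The quasi-periodicity of $\sigma$ says that $U^1_v\vartheta=\pm\vartheta$ for $v\in\Z^2$, with the plus sign for $v\in2\Z^2$. In particular $\abs\vartheta$ is periodic. At a zero $\lambda$ of a function $f$ we write $f'(\lambda)=\lim_{z\to\lambda}f(z)/(z-\lambda)$.

We first discretize $\cF_{1/4}$. Let $Sf$ be the restriction of $\Pi_{1/4}f$ to $\Z^2$. Given $f=F\e^{-\pi\abs z^2/8}\in\cF_{1/4}$ and $z\notin\Z^2$, integrate
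\[
\zeta\mapsto\frac{F(\zeta)\,\e^{\frac{3\pi}4\bar z(\zeta-z)}}{\sigma(\zeta)(\zeta-z)}
\]
over the boundary of the square $[-j-\frac12,j+\frac12]^2$. There $\abs{\sigma(\zeta)}\ge c\,\e^{\pi\abs\zeta^2/2}$, so the integral tends to zero as $j\to\infty$. The residue theorem gives
\[
f(z)=\sum_{\lambda\in\Z^2}R_0(z,\lambda)f(\lambda),\qquad
R_0(z,\lambda)=\frac43\,\frac{\vartheta(z)}{\vartheta'(\lambda)(z-\lambda)}\,\overline{\Pi_{3/4}(z,\lambda)} .
\]
Thus $R=\Pi_{1/4}R_0$ is rapid and $RS=\Pi_{1/4}$. Dilating by $2$, we get rapid operators $S',R'$ for $\cF_{1/16}$ and the lattice $2\Z^2$, with $R'S'=\Pi_{1/16}$.

Next, let $g(z)=\vartheta(z/2)/\vartheta(z/4)$. This is $\e^{-3\pi\abs z^2/32}$ times an entire function whose zeros are simple and form the set $\Sigma$, and $\abs g$ is periodic. Multiplication by $g$ therefore maps $\cF_{1/16}$ into $\cF_{1/4}$. Let $Jf$ be the restriction of $\Pi_{1/4}f$ to $\Sigma$, and define the rapid operator $I:\ell^2(\Sigma)\to\cF_{1/4}$ by
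\[
I(z,\lambda)=16\,\frac{g(z)}{g'(\lambda)(z-\lambda)}\,\Pi_{1/16}(z,\lambda).
\]
Then $JI=1$, so the functions in the range of $\Pi_{1/4}-IJ$ vanish on $\Sigma$. Put
\[
D=g^{-1}(\Pi_{1/4}-IJ).
\]
Its kernel $D(z,z')$ is $\e^{-\pi\abs z^2/32}$ times an entire function of $z$. It is bounded by $C\e^{-c\abs{z-z'}^2}$ when $z$ is at distance at least $\frac12$ from $\Sigma$, since $\abs g\ge c$ there. The bound extends to each remaining disc by the maximum principle, after a magnetic translation of the center of the disc to the origin. So $D$ is rapid, it maps into $\cF_{1/16}$, and
\[
IJ+gD=\Pi_{1/4},\qquad DI=0,\qquad Jg\Pi_{1/16}=0,\qquad Dg\Pi_{1/16}=\Pi_{1/16}.
\]
The relations \eqref{relations} now follow by substitution for
\[
p=SR,\quad p'=S'R',\quad A=SI,\quad B=SgR',\quad A'=JR,\quad B'=S'DR .
\]

All the operators above intertwine the appropriate magnetic translations by $v\in16\Z^2$. For such $v$ the phase in $U_v^{1/4}$ equals $1$ on $\Z^2$, and the phase in $U_v^{1/16}$ equals $1$ on $2\Z^2$. Hence $p,A,B,A',B'$ are $16\Z^2$-periodic. Finally, $S$ and $R$ identify the Bloch bundle of $p$ with the magnetic Bloch bundle of $\cF_{1/4}$. The latter has rank $16^2/4=64$, and its Chern number is the Hall conductance of a Landau level, which is $\pm1$ according to the orientation \cite{BES,ASS}.
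\end{proof}

\end{document}
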